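\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mol}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title[A Crippa--De Lellis estimate for $BV$ vector fields]{A Crippa--De Lellis estimate for $BV$ vector fields and endpoint stability for advection-diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

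\begin{document}

\begin{abstract}
We prove a quantitative Lusin--Lipschitz estimate for flows of vector fields of bounded variation. Outside a set of measure $\eps$, a flow with bounded compression is bi-Lipschitz with constant $\exp(C(1+K/\eps)^n)$, where $K$ is the time integral of the total variation of the field and $n$ depends only on the dimension. No other information on the field enters, and nothing is assumed on its divergence. The estimate also holds for approximate trajectories. From it we derive stability estimates with sharp rates for advection-diffusion equations with $BV$ velocity fields, uniformly in the diffusivity.
\end{abstract}

\maketitle

\section{Introduction}

A tracer $\theta$ that is carried by a fluid with velocity $u$ and spreads with molecular diffusivity $\kappa\ge0$ obeys the advection-diffusion equation
\begin{equation}\label{eq:ad}
\left\{\begin{array}{rcll}
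\partial_t\theta+\nabla\cdot(u\theta)&=&\kappa\Delta\theta&\text{ in }(0,T)\times\R^d,\\
\theta(0,\cdot)&=&\theta^0&\text{ in }\R^d.
\end{array}\right.
\end{equation}
Velocity fields with shear layers or shocks are discontinuous, and the natural class for them is the space $BV$ of functions of bounded variation. Much of what is known about \eqref{eq:ad} for small $\kappa$ rests on the flow
\begin{equation}\label{eq:ode}
\partial_tX_t=u(t,X_t),\qquad X_0=\mathrm{id}.
\end{equation}
For rough fields one asks that \eqref{eq:ode} hold for almost every starting point and that $(X_t)_\#\Leb^d\le M\Leb^d$ for all $t$. Such an $X$ is a \emph{regular Lagrangian flow} with compression constant $M$. Under bounds on the divergence, existence and uniqueness are due to DiPerna and Lions \cite{DL} for Sobolev fields and to Ambrosio \cite{Amb} for $BV$ fields. Bianchini and Bonicatto \cite{BB} treated nearly incompressible $BV$ fields, and so proved Bressan's compactness conjecture \cite{Br1}; see also \cite{ABRV}. These theorems are qualitative.

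The central quantitative result of the theory is the estimate of Crippa and De Lellis \cite{CDL}, which builds on \cite{ALM}. If $p>1$, then in any ball there is a set of measure at most $\eps$ outside of which
\begin{equation}\label{eq:cdl}
\Lip X_t\le\exp\bigl(C\eps^{-1/p}\|\nabla u\|_{L^1(L^p)}\bigr).
\end{equation}
It yields compactness, approximate differentiability and lower bounds on mixing. Seis \cite{Seis} found its Eulerian counterpart, a stability estimate in a Kantorovich--Rubinstein distance with logarithmic cost. Navarro-Fern\'andez, Schlichting and Seis \cite{NSS} extended that estimate to $\kappa>0$, and their paper is our starting point. All these proofs use the boundedness of the maximal operator on $L^p$, and the case $p=1$ is left open in \cite{CDL,Seis,NSS}.

At this endpoint, the estimates of Jabin \cite{Jab}, Bouchut and Crippa \cite{BC} and Nguyen \cite{Ngu} depend on finer properties of $Du$ than its mass. Bianchini and De Nitti \cite{BDN} proved that flows of nearly incompressible $BV$ fields are differentiable in measure, a property weaker than approximate differentiability \cite{AM}. Bonicatto and Marconi \cite{BM} obtained Lusin--Lipschitz regularity for autonomous divergence-free fields in the plane. Their constant depends on the individual field and is not explicit in $\eps$, and they point out that an analogue of \eqref{eq:cdl} is missing even in that setting. For divergence-free $BV$ fields, Huysmans and Said \cite{HS} bounded the mixing scale from below in terms of a tower of exponentials. On the negative side, Bou-Rabee and Cooperman \cite{BRC} recently disproved Bressan's mixing conjecture \cite{Br2}, so \eqref{eq:cdl} is false for $p=1$.

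This raises the question whether the total variation of $u$ controls the Lusin--Lipschitz constant of the flow at all. We show that it does, and that the loss with respect to \eqref{eq:cdl} is only a power in the exponent: outside a set of measure $\eps$,
\begin{equation}\label{eq:new}
\Lip X_t\le\exp\Bigl(C\bigl(1+MK/\eps\bigr)^n\Bigr),\qquad K=\int_0^T|Du(t,\cdot)|(\R^d)\,dt,
\end{equation}
where $C$ and $n$ depend only on $d$. A mixing or stability bound concerns one prescribed small scale. In \eqref{eq:new}, a single exceptional set has to serve all scales, so the contributions of infinitely many scales must be summed.

The proof counts the episodes in which the neighborhood of a trajectory is strongly strained. In each episode, either the direction of $\nabla u$ oscillates in a tube around the trajectory, or it is almost constant there. Episodes of the first kind are rare by orthogonality in $L^2(|\nabla u|)$. In those of the second kind we find a part of the tube that carries much of $|\nabla u|$ and is met by few other episodes. Several ingredients have predecessors. Counting by orthogonality is the principle of quantitative differentiation, as in Jones \cite{Jon}, and our selection resembles that of C\'ordoba and Fefferman \cite{CF}. Thin slabs adapted to a rank-one direction are basic to \cite{Amb,BB}. For directions of higher rank we combine a Lipschitz truncation in the spirit of \cite{AF}, a covering by tubes along mollified flows like that of Yang \cite{Yang}, and the weak $L^1$ argument of De Philippis and Rindler \cite{DPR}. The proof of \eqref{eq:new} uses neither Alberti's rank-one theorem nor the results of \cite{Amb,BB}.

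\medskip
\emph{Notation:} Balls $B_r(x)$ are closed, $B_r=B_r(0)$, and $\Leb^d$ is Lebesgue measure. Matrices carry the Euclidean norm, and $(\nabla u)_{ik}=\partial_ku_i$. We write $\osc_Af$ for the diameter of $f(A)$. We fix a smooth radial probability density $\varphi$ that is supported in $B_1$ and positive on $B_{1/2}$, and set $\varphi_s=s^{-d}\varphi(\cdot/s)$. Spatial mollification is denoted by $\mol gs=g*\varphi_s$, with $\mol g0=g$. Unless stated otherwise, $C$ and the constants in $\lesssim$ and $O(\cdot)$ depend only on $d$.

\medskip
\emph{Plan of the paper:} Section~\ref{s:results} states the results and Section~\ref{s:optimal} discusses their sharpness. Section~\ref{s:tubes} introduces the tubes that we count. Theorem~\ref{thm:1} is proved in Section~\ref{s:main} from a structure result for a single tube, which is established in Section~\ref{s:structure}. Section~\ref{s:pde} contains the proof of Theorem~\ref{thm:2}.

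\section{Main results}\label{s:results}

We consider Borel vector fields
\begin{equation}\label{eq:BV}
u\in L^1((0,T);BV(\R^d;\R^d)),\qquad K=\int_0^T|Du(t,\cdot)|(\R^d)\,dt,
\end{equation}
in any dimension $d\ge1$. To cover flows, perturbed flows and diffusions in one statement, we work with measures on the path space $\Gamma=C([0,T];\R^d)$.

\begin{definition}
Let $\delta\ge0$. A curve $\gamma\in\Gamma$ is a $\delta$-trajectory of $u$ if $u(\cdot,\gamma(\cdot))$ is integrable and
\[
\Bigl|\gamma(t)-\gamma(s)-\int_s^tu(\tau,\gamma(\tau))\,d\tau\Bigr|\le\delta\qquad\text{for all }s,t\in[0,T].
\]
A Borel measure $P$ on $\Gamma$ has compression at most $M$ if $P(\{\gamma:\gamma(t)\in A\})\le M\Leb^d(A)$ for all $t\in[0,T]$ and all Borel sets $A\subset\R^d$.
\end{definition}

Throughout the paper, $n=12(d+1)(d+2)(d+3)^2$. Our main result is the following.

\begin{theorem}\label{thm:1}
Let $u$ satisfy \eqref{eq:BV} and let $\delta\ge0$. Let $P$ be a measure with compression at most $M$ that is concentrated on $\delta$-trajectories of $u$. For every $\lambda\ge1$ there is a closed set $G\subset\Gamma$ such that $P(\Gamma\setminus G)\lesssim MK/\lambda$ and
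\begin{equation}\label{eq:main}
|\gamma(t)-\gamma'(t)|\le\exp(C\lambda^n)\bigl(|\gamma(s)-\gamma'(s)|+\delta\bigr)
\end{equation}
for all $\gamma,\gamma'\in G$ and all $s,t\in[0,T]$.
\end{theorem}

Take $\delta=0$, $\lambda=1+CMK/\eps$, and let $P$ be the image of $\Leb^d$ under $x\mapsto X_\cdot(x)$. This gives the announced endpoint version of \eqref{eq:cdl}.

\begin{corollary}\label{cor:flow}
Let $u$ satisfy \eqref{eq:BV} and let $X$ be a regular Lagrangian flow of $u$ with compression constant $M$. For every $\eps>0$ there is a set $E\subset\R^d$ with $\Leb^d(E)\le\eps$ such that
\[
L^{-1}|x-y|\le|X_t(x)-X_t(y)|\le L|x-y|,\qquad L=\exp\bigl(C(1+MK/\eps)^n\bigr),
\]
for all $x,y\notin E$ and all $t\in[0,T]$.
\end{corollary}

In particular, flows with common bounds on $K$ and $M$ are equi-Lipschitz outside sets of uniformly small measure. This is a quantitative form of the compactness theorem of \cite{BB}. By Rademacher's theorem, $X_t$ is approximately differentiable almost everywhere. Uniqueness of the flow follows by applying Theorem~\ref{thm:1} to the sum of the measures induced by two flows. Fields that are only locally of bounded variation are handled by a cutoff, after restricting $P$ to curves that stay in a ball.

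We turn to \eqref{eq:ad}. For $\alpha\in(0,1]$ and $\delta>0$, consider the concave cost $c(z)=\log^\alpha(1+z/\delta)$. For integrable functions with the same integral, let
\begin{equation}\label{eq:D}
\D_{\delta,\alpha}(\theta_1,\theta_2)=\sup\Bigl\{\int_{\R^d}\zeta\,(\theta_1-\theta_2)\,dx:\ \zeta\text{ bounded},\ |\zeta(x)-\zeta(y)|\le c(|x-y|)\Bigr\}.
\end{equation}
By Kantorovich--Rubinstein duality \cite[Theorem 1.14]{Vil}, this is the least cost of transporting $(\theta_1-\theta_2)^+$ to $(\theta_1-\theta_2)^-$. For nonnegative functions it is also the least cost of transporting $\theta_1$ to $\theta_2$. The distance used in \cite{Seis,NSS} is $\D_{\delta,1}$. Solutions of \eqref{eq:ad} are always taken weakly continuous in time.

\begin{theorem}\label{thm:2}
Let $0<\alpha<1/n$. For $i=1,2$, let $u_i$ satisfy \eqref{eq:BV}, let $\kappa_i\ge0$, and let $\theta_i\in L^\infty(L^1\cap L^\infty)$ be a distributional solution of \eqref{eq:ad} with data $u_i,\kappa_i,\theta_i^0$, where $\int\theta_1^0=\int\theta_2^0$. Let $K_1$ be the quantity $K$ for $u_1$. Assume one of the following.
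\begin{enumerate}[label=\textup{(\alph*)}]
\item Both fields are bounded, with $\nabla\cdot u_i\in L^1(L^1)$ and $(\nabla\cdot u_i)^-\in L^1(L^\infty)$. In this case set $\varkappa=|\sqrt{\kappa_1}-\sqrt{\kappa_2}|$.
\item Both solutions are nonnegative. In this case set $\varkappa=\sqrt{\kappa_1}+\sqrt{\kappa_2}$.
\end{enumerate}
Then, for every $\delta>0$,
\begin{equation}\label{eq:stab}
\sup_{0\le t\le T}\D_{\delta,\alpha}(\theta_1(t),\theta_2(t))\lesssim\D_{\delta,\alpha}(\theta_1^0,\theta_2^0)+1+K_1+\frac{\|u_1-u_2\|_{L^1(L^1)}+\varkappa\sqrt T}{\delta}.
\end{equation}
The implicit constant depends only on $d$, $\alpha$, the norms $\|\theta_i\|_{L^\infty(L^1\cap L^\infty)}$ and, in case \textup{(a)}, the norms $\|(\nabla\cdot u_i)^-\|_{L^1(L^\infty)}$.
\end{theorem}

Case (a) carries the estimate of \cite[Theorem 1]{NSS} to weakly compressible $BV$ fields, with a power of the logarithm as cost. As there, the error is linear in $|\kappa_1-\kappa_2|$ near a fixed positive diffusivity, and no hypothesis on $\nabla\theta_i$ is needed here. Case (b) allows a singular divergence and gives the rate $\sqrt\kappa$ in the zero-diffusivity limit for uniformly bounded solutions.

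\section{On the optimality of the estimates}\label{s:optimal}

\emph{The exponent in Theorem~\ref{thm:1}.} The theorem would be false with $n=1$. To see this, let $u$ be a smooth divergence-free field on the torus $\R^2/\mathbb Z^2$, with cost $K>0$ per period. Color the lower and upper halves of the torus differently. Suppose that at time $T$ each color fills at least a third of every ball of a small radius $\eps$.

Extend $u$ periodically and cut it off outside the region visited by the trajectories that end in $[-R,R]^2$. The new field has cost $4R^2K+O_u(R)$. Apply Theorem~\ref{thm:1} to these trajectories with $\lambda=C(1+K)$. For large $R$ we find a unit square in which the end points of exceptional curves have measure at most $1/100$. The end points of curves that start within distance $1/400$ of the color interface also have measure $1/100$. Disjoint balls of radius $\eps$ fill half of the square, so one of them contains two points of different colors that lie in neither set. Estimate \eqref{eq:main} for these two curves gives
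\[
|\log\eps|\lesssim(1+K)^n.
\]
On the other hand, \cite[Theorem 1.2]{BRC} provides for every large $m$ such a field with $K\lesssim m$ and $|\log\eps|=m\log m$. Our value of $n$ is certainly wasteful, and we do not determine the best one.

\medskip
\emph{The rates in Theorem~\ref{thm:2}.} The rate of weak convergence in \eqref{eq:stab} is the smallest $\delta$ that keeps the right-hand side bounded. It cannot be improved uniformly over the data. Let $\theta^0=\varphi(x)(1+\sin(x_1/\eps))$, and compare the constant solution with the one obtained by translating over the distance $\pi\eps$ in the direction $x_1$, or by diffusing with $\kappa T=\eps^2$. In both cases the numerator in \eqref{eq:stab} is of order $\eps$. By concavity, $\zeta=\frac12c(\eps)\sin(x_1/\eps)$ is allowed in \eqref{eq:D}. For small $\eps$ it shows that the final distance is $\gtrsim\log^\alpha(1+\eps/\delta)$, which is bounded only if $\delta\gtrsim\eps$.

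\medskip
\emph{The sign condition.} Nonnegativity cannot be dropped in case (b). For $u(x)=\operatorname{sign}x$ on the line, the function $\operatorname{sign}(x)\one_{|x|<t}$ solves \eqref{eq:ad} with $\kappa=0$ and zero datum; see \cite{ABRV}.

\section{Tubes around trajectories}\label{s:tubes}

In Sections~\ref{s:tubes}--\ref{s:structure}, $\lambda$ is an integer that exceeds a sufficiently large dimensional constant. We set
\begin{equation}\label{eq:par}
\Lambda=\lambda^{d+1},\qquad h=\lambda^{-(d+3)},\qquad\rho=h^{d+2},\qquad\eta=\rho^{2d+2},\qquad N=\eta^{-(d+3)}.
\end{equation}
Then $N^6=\lambda^n$, and we will often use that
\[
\lambda\Lambda h=1/\lambda,\qquad\lambda\Lambda\rho\le h^{d+1},\qquad\Lambda^{d+2}\le1/\rho.
\]
For a field $u$ that is smooth in space, let $\mu=|\nabla u|\,dx\,dt$. Given a curve $\gamma$, a radius $r$ and a compact interval $I$, we define the tube and its \emph{strain} by
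\[
Q(\gamma,r,I)=\{(t,x):t\in I,\ |x-\gamma(t)|\le r\},\qquad S(\gamma,r,I)=r^{-d}\mu(Q(\gamma,r,I)),
\]
and we put $S^*(\gamma,I)=\sup_{r>0}S(\gamma,r,I)$. Theorem~\ref{thm:1} will be reduced to the following setting, which we assume from now on.
\begin{enumerate}[label=(H\arabic*)]
\item The field $u$ and all its spatial derivatives belong to $L^1(L^\infty)$, and $\mu$ has total mass at most $K$.
\item $P$ is a finite measure with compression at most $1$, concentrated on a compact set $\Gamma_0$ of $\delta$-trajectories of $u$, where $\delta>0$.
\item $S(\gamma,r,[0,T])\le\Lambda/2$ for all $\gamma\in\Gamma_0$ and all $r\le r_*:=\lambda N\delta/h$.
\end{enumerate}
By (H1), $S$ is continuous in $\gamma$, $r$ and the endpoints of $I$. Moreover $S^*$ is continuous in the endpoints of $I$, because it is subadditive and $S^*(\gamma,I)\lesssim\int_I\|\nabla u\|_{L^\infty}dt$.

\begin{lemma}\label{lem:riesz}
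If $S^*(\gamma,I)\le\Lambda$, then for every $R>0$
\[
\iint_{Q(\gamma,R,I)}|u(t,x)-u(t,\gamma(t))|\,dx\,dt\le\Lambda R^{d+1},\qquad\int_I|\mol uR-u|(t,\gamma(t))\,dt\lesssim\Lambda R.
\]
If in addition $d\ge2$ and $S(\gamma,R,I)\lesssim\tau^d$ for some $\tau\in(0,1]$, then the last integral is $\lesssim\Lambda\tau R$.
\end{lemma}

\begin{proof}
Integrate $|u(x+z)-u(x)|\le R\int_0^1|\nabla u(x+sz)|\,ds$ over $z\in B_R$. This bounds the first integral by $R^d\int_0^RS(\gamma,s,I)\,ds$. The second integral is at most $CR^{-d}$ times the first. For the last claim use $S(\gamma,s,I)\le\Lambda$ if $s\le\tau R$, and $S(\gamma,s,I)\lesssim(\tau R/s)^d$ if $\tau R\le s\le R$.
\end{proof}

The next definition describes the episodes that we count.

\begin{definition}[Active tubes]\label{def:active}
Let $\gamma\in\Gamma_0$, let $r\in2^{\mathbb Z}$ with $r\ge r_*$, and let $I\subset[0,T]$ be a compact interval with rational endpoints. The triple $e=(\gamma,r,I)$ is an active tube of $\gamma$ if $S^*(\gamma,I)\le\Lambda$ and one of the following holds.
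\begin{enumerate}[label=\textup{(A\arabic*)}]
\item $S(\gamma,hr,I)\ge2^{-d-1}\Lambda$.
\item There is $\gamma^*\in\Gamma_0$ with $S^*(\gamma^*,I)\le\Lambda$ such that $|\gamma^*-\gamma|\le hr$ at the left endpoint of $I$ and $|\gamma^*-\gamma|\ge4\lambda hr$ at the right endpoint.
\end{enumerate}
We write $Q(e)=Q(\gamma,r,I)$.
\end{definition}

The whole setting is invariant under the dilation $x\mapsto x/r$, $r\in2^{\mathbb Z}$, if $u$ and $\delta$ are divided by $r$, and $P$ and $K$ by $r^d$. When studying one active tube we may therefore assume $r=1$, and then $N\delta\le h/\lambda$.

\begin{lemma}\label{lem:mass}
Every active tube satisfies $\rho^dr^d\le\mu(Q(\gamma,r/64,I))\le\mu(Q(e))\le\Lambda r^d$.
\end{lemma}

\begin{proof}
Only the first inequality in case (A2) needs an argument. Let $r=1$ and suppose that it fails. Then the Lipschitz constant of $\mol u\rho(t,\cdot)$ on $B_{1/128}(\gamma(t))$ has time integral $O(1)$ over $I$. By Lemma~\ref{lem:riesz}, both $\gamma$ and $\gamma^*$ solve the integral equation for $\mol u\rho$ on $I$ up to an error $O(\Lambda\rho+\delta)=O(h)$. Gronwall's lemma and continuity give $|\gamma^*-\gamma|\lesssim h$ on $I$. This contradicts (A2).
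\end{proof}

Let $\Gamma_*$ be the set of curves in $\Gamma_0$ that have $N^5$ active tubes with pairwise disjoint time intervals. There are countably many pairs $(r,I)$, and for each of them the set of $\gamma$ for which $(\gamma,r,I)$ is active is compact. Hence $\Gamma_*$ is a Borel set, and we can choose $N^5$ such tubes for each $\gamma\in\Gamma_*$ in a Borel way. Let $\Omega$ be the collection of all chosen tubes. We identify it with $\Gamma_*\times\{1,\dots,N^5\}$ and equip it with the product $\nu$ of $P$ and counting measure. A generic element of $\Omega$ is written $e'=(\gamma',r',I')$. For a bounded Borel function $\psi$ on $[0,T]\times\R^d$ we introduce the seminorm
\[
[\psi]_r=\int_{\{r'\le r\}}\osc_{Q(e')}\psi\,d\nu(e').
\]
The integrand is measurable for the completion of $\nu$, since projections of Borel sets are universally measurable. The following lemma is our tool for estimating this seminorm.

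\begin{lemma}\label{lem:inter}
Let $J$ be a compact interval, $\ell>0$, $\xi\in C(J;\R^d)$ and $V\in L^1(J;\R^d)$. Assume that $|\xi(t)-\xi(s)-\int_s^tV|\le\delta$ for all $s,t\in J$, and that
\begin{equation}\label{eq:interhyp}
\frac1\ell\iint_{Q(\xi,4\ell,J)}|u(t,x)-V(t)|\,dx\,dt+\mu(Q(\xi,5\ell,J))\lesssim\Lambda\ell^d.
\end{equation}
If $r'\le\ell$ and $Q(e')$ meets $Q(\xi,\ell,J)$, set
\[
\omega(e')=\begin{cases}\min\bigl\{1,\bigl(r'+\osc_{I'}(\gamma'-\xi)\bigr)/\ell\bigr\}&\text{if }I'\subset J,\\1&\text{if }I'\not\subset J.\end{cases}
\]
For all other $e'$ set $\omega(e')=0$. Then $\int_\Omega\omega\,d\nu\lesssim\Lambda\rho^{-d}\ell^d$.
\end{lemma}

\begin{proof}
For an interval $J'\subset J$ let
\[
W(\gamma',J')=\frac1\ell\int_{J'}\one_{|\gamma'(t)-\xi(t)|\le4\ell}\,|u(t,\gamma'(t))-V(t)|\,dt.
\]
The compression bound and \eqref{eq:interhyp} give $\int W(\gamma',J)\,dP\lesssim\Lambda\ell^d$. If $\omega(e')\neq0$, then $2\delta\le r'\le\ell$, and $|\gamma'-\xi|\le2\ell$ at some time in $I'\cap J$.

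Suppose first that $I'\not\subset J$. Then $I'$ contains an endpoint of $J$, so each curve has at most two such tubes in $\Omega$. Either $|\gamma'-\xi|\le4\ell$ on all of $J$, or this distance passes from $2\ell$ to $4\ell$, in which case $W(\gamma',J)\ge1$. The curves of both kinds have measure $\lesssim\Lambda\ell^d$.

Now let $I'\subset J$. If $|\gamma'-\xi|$ exceeds $4\ell$ somewhere on $I'$, then $\omega(e')\le1\le W(\gamma',I')$. Otherwise
\[
\omega(e')\le W(\gamma',I')+2r'/\ell\qquad\text{and}\qquad Q(e')\subset Q_5:=Q(\xi,5\ell,J).
\]
The intervals of one curve are disjoint, so the terms $W(\gamma',I')$ contribute $\lesssim\Lambda\ell^d$. For a fixed radius $r'$, Lemma~\ref{lem:mass}, Fubini's theorem and the compression bound show that the tubes contained in $Q_5$ have $\nu$-measure at most
\[
(\rho r')^{-d}\int\mu\bigl(Q(\gamma',r',J)\cap Q_5\bigr)\,dP(\gamma')\lesssim\rho^{-d}\mu(Q_5)\lesssim\Lambda\rho^{-d}\ell^d.
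\]
It remains to multiply by $2r'/\ell$ and to sum over dyadic $r'\le\ell$.
\end{proof}

The weight $\omega$ is designed for the following bound. If $\psi(t,x)=\one_J(t)\psi_0(x-\xi(t))$, where $\psi_0$ is Lipschitz and supported in $B_\ell$, then
\begin{equation}\label{eq:bump}
\osc_{Q(e')}\psi\le2\ell\Lip(\psi_0)\,\omega(e')\qquad\text{whenever }r'\le\ell.
\end{equation}

\section{The Lipschitz estimate in the $BV$ setting: Proof of Theorem~\ref{thm:1}}\label{s:main}

The local part of the proof is contained in the following alternative.

\begin{proposition}\label{prop:alt}
For every $e=(\gamma,r,I)\in\Omega$, at least one of the following holds.
\begin{enumerate}
\item[\textup{(O)}] There is a Borel function $\psi$ that vanishes outside $Q(e)$ and satisfies
\[
|\psi|\le1,\qquad[\psi]_r\le r^d,\qquad\int\psi\,d\mu=0,\qquad\Bigl|\iint\psi\,\nabla u\,dx\,dt\Bigr|\ge N^{-2}r^d.
\]
\item[\textup{(C)}] There are Borel sets $A\subset Q(e)$ and $Z\subset\Gamma_0$ with $\mu(A)\ge N^{-2}r^d$, $P(Z)\lesssim\mu(A)/\lambda$, and
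\[
\nu\bigl(\{e':r'\le r,\ \gamma'\notin Z,\ Q(e')\cap A\ne\emptyset\}\bigr)\le Nr^d.
\]
\end{enumerate}
\end{proposition}

In case (O), the direction of $\nabla u$ oscillates in the tube. In case (C), we call $A$ a \emph{core}. We postpone the proof to Section~\ref{s:structure} and first deduce the theorem.

\begin{lemma}\label{lem:count}
It holds that $P(\Gamma_*)\lesssim K/\lambda$.
\end{lemma}

\begin{proof}
We select tubes $e_1,e_2,\dots$ in $\Omega$, with radii $r_1,r_2,\dots$, one at a time. For each selected tube we fix one of the two alternatives. We put $\chi_i(e')=\osc_{Q(e')}\psi_i$ in case (O), and $\chi_i(e')=\one_{Q(e')\cap A_i\ne\emptyset}$ in case (C). After $j\ge0$ steps, a tube $e'$ is called available if
\[
\sum_{i\le j}\one_{r'\le r_i}\,\chi_i(e')<1.
\]
If there are available tubes, let $e_{j+1}$ be one of maximal radius. It exists because the radii are dyadic and, by Lemma~\ref{lem:mass}, bounded. The set of available tubes shrinks with $j$, so the selected radii do not increase. Hence
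\begin{equation}\label{eq:avail}
\sum_{i<j}\chi_i(e_j)<1\qquad\text{for every }j.
\end{equation}

Consider any finite number of steps. By \eqref{eq:avail}, the cores are pairwise disjoint. Thus
\begin{equation}\label{eq:packC}
N^{-2}\sum_{\rm(C)}r_i^d\le\sum_{\rm(C)}\mu(A_i)\le K.
\end{equation}
For the tubes of type (O), choose matrices $U_i$ of norm one with $\iint\psi_i\,U_i:\nabla u\ge N^{-2}r_i^d$, and let $\Psi=\sum_{\rm(O)}\psi_iU_i$. Since $\psi_j$ has mean zero, $|\int\psi_i\psi_j\,d\mu|\le\chi_i(e_j)\mu(Q(e_j))$ for $i<j$. Together with \eqref{eq:avail} and Lemma~\ref{lem:mass}, this gives $\int|\Psi|^2d\mu\le3\Lambda\sum_{\rm(O)}r_i^d$. By the Cauchy--Schwarz inequality,
\[
N^{-2}\sum_{\rm(O)}r_i^d\le\int|\Psi|\,d\mu\le\Bigl(3\Lambda K\sum_{\rm(O)}r_i^d\Bigr)^{1/2},
\]
and therefore
\begin{equation}\label{eq:packO}
\sum_{\rm(O)}r_i^d\le3\Lambda N^4K.
\end{equation}

All radii are at least $r_*>0$. So \eqref{eq:packC} and \eqref{eq:packO} force the selection to stop after finitely many steps, and then no tube is available. Let $Z$ be the union of the sets $Z_i$. By \eqref{eq:packC}, $P(Z)\lesssim K/\lambda$. We integrate the inequality $\sum_i\one_{r'\le r_i}\chi_i(e')\ge1$ over the tubes with $\gamma'\notin Z$ and obtain
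\[
N^5P(\Gamma_*\setminus Z)\le\sum_{\rm(O)}r_i^d+N\sum_{\rm(C)}r_i^d\le4\Lambda N^4K.
\]
The claim follows because $\Lambda/N\le1/\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
We may assume that $M=1$ and that $\lambda$ is a large integer. We may also assume $K>0$, since otherwise $u=0$. It suffices to prove \eqref{eq:main} for $s\le t$, because the case $s\ge t$ follows by reversing time and intersecting the two good sets. Finally, \eqref{eq:main} passes to the closure of $G$.

\emph{The estimate under \textup{(H1)--(H3)}.} Let $\gamma,\gamma'\in\Gamma_0\setminus\Gamma_*$ and $D=\max\{|\gamma-\gamma'|,r_*\}$. Set $s_0=s$, and let $s_{i+1}$ be the first time $\tau\in(s_i,t]$, if there is one, at which
\[
D(\tau)=16\lambda D(s_i)\qquad\text{or}\qquad\max\{S^*(\gamma,[s_i,\tau]),S^*(\gamma',[s_i,\tau])\}=\Lambda.
\]
In the first case, choose a dyadic $r$ with $D(s_i)<hr\le2D(s_i)$. Then the two distance conditions in (A2) hold strictly on $[s_i,s_{i+1}]$. In the second case, one of the two curves has strain larger than $\Lambda/2$ at some radius $R$, and $R>r_*$ by (H3). For the dyadic $r$ with $R\le hr<2R$, condition (A1) holds strictly. In both cases, shrinking the interval slightly produces an active tube of $\gamma$ or $\gamma'$ with time interval in $(s_i,s_{i+1})$. As neither curve lies in $\Gamma_*$, there are at most $2N^5-2$ completed steps. Consequently,
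\begin{equation}\label{eq:smoothest}
|\gamma(t)-\gamma'(t)|\le(16\lambda)^{2N^5}\bigl(|\gamma(s)-\gamma'(s)|+r_*\bigr).
\end{equation}

\emph{The case of finite $P$ and $\delta>0$.} Let $u$ and $P$ be as in the theorem, and put $\tilde u=\mol u\delta$. This field satisfies (H1), and $\|u-\tilde u\|_{L^1(L^1)}\le\delta K$. By the compression bound and Chebyshev's inequality, all curves outside a set of measure $K/\lambda$ are $2\lambda\delta$-trajectories of $\tilde u$. The corresponding radius in (H3) is $r_*=2\lambda^2N\delta/h$. For every $x$,
\[
\sup_{r\le r_*}r^{-d}\int_{B_r(x)}|\nabla\tilde u|\lesssim\sum_{i\ge0,\ 2^i\delta\le2r_*}(2^i\delta)^{-d}\,|Du|(B_{2^{i+1}\delta}(x)).
\]
The sum has $O(\log\lambda)$ terms, each with space-time integral $\lesssim K$. So the bound in (H3) holds for $\tilde u$ outside a set of curves of measure $\lesssim K\Lambda^{-1}\log\lambda\lesssim K/\lambda$. By inner regularity, there is a compact $\Gamma_0$ with $P(\Gamma\setminus\Gamma_0)\lesssim K/\lambda$ such that $\tilde u$, $2\lambda\delta$ and $P|_{\Gamma_0}$ satisfy (H1)--(H3). Take $G=\Gamma_0\setminus\Gamma_*$. Lemma~\ref{lem:count} bounds the measure of its complement, and \eqref{eq:smoothest} gives \eqref{eq:main} with the constant $\exp(N^6)=\exp(\lambda^n)$.

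\emph{The general case.} Apply the previous step with $\delta+1/j$ to the restriction of $P$ to $\{|\gamma(0)|\le j\}$, which is finite. This gives sets $G_j$. Since $\Gamma$ is separable, a subsequence converges in the sense of Kuratowski to a closed set $G$; see \cite[\S29]{Kur}. Every curve of $G$ is then a limit of curves $\gamma_j\in G_j$, so \eqref{eq:main} holds on $G$. A curve outside $G$ lies in only finitely many of these $G_j$, so $P(\Gamma\setminus G)\lesssim K/\lambda$ by Fatou's lemma.
\end{proof}

\section{The structure of an active tube: Proof of Proposition~\ref{prop:alt}}\label{s:structure}

We fix $e=(\gamma,1,I)\in\Omega$ and write $[\psi]=[\psi]_1$. We assume that (O) fails and construct a core.

\medskip
\emph{The direction of the gradient.} Let $J\subset I$ be a compact interval. By Lemma~\ref{lem:riesz}, we can apply Lemma~\ref{lem:inter} with $\xi=\gamma$, $V=u(\cdot,\gamma)$ and $\ell=1$. Let $\mathcal B(J)$ be the set of those $e'$ with $r'\le1$ for which $Q(e')$ meets $Q(\gamma,1,J)$ and either $r'>h$ or $I'\not\subset J$. On this set $\omega\ge h$, so
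\begin{equation}\label{eq:big}
\nu(\mathcal B(J))\lesssim\Lambda\rho^{-d}/h\le1/\eta,\qquad\text{and in particular}\qquad\nu(\mathcal B(J))\le N.
\end{equation}
Moreover, by \eqref{eq:bump}, every Lipschitz function $\psi_0$ supported in $B_1$ satisfies
\begin{equation}\label{eq:coarse}
\bigl[\one_J(t)\psi_0(x-\gamma(t))\bigr]\lesssim\Lambda\rho^{-d}\Lip(\psi_0).
\end{equation}

Let $\phi(t,x)=\one_I(t)(1-|x-\gamma(t)|)^+$. By Lemma~\ref{lem:mass}, $\int\phi\,d\mu\ge\rho^d/2$. We define
\[
\sigma=\frac{\iint\phi\,\nabla u\,dx\,dt}{\int\phi\,d\mu},\qquad\text{so that }|\sigma|\le1.
\]
Call a Borel function $\psi$ \emph{admissible} if it vanishes outside $Q(e)$ and $\sup|\psi|+[\psi]\lesssim1/\eta$. In that case $\tilde\psi=\psi-\phi\int\psi\,d\mu/\int\phi\,d\mu$ has mean zero for $\mu$, and \eqref{eq:coarse} gives
\[
\sup|\tilde\psi|+[\tilde\psi]\lesssim\Lambda^2\rho^{-2d}/\eta\le\eta^{-2}.
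\]
Since (O) fails, $|\iint\tilde\psi\,\nabla u|\lesssim N^{-2}\eta^{-2}$. By the definition of $\sigma$, this implies
\begin{equation}\label{eq:flat}
\Bigl|\iint\psi\,\bigl(\nabla u-\sigma|\nabla u|\bigr)\,dx\,dt\Bigr|\lesssim\frac\eta N\qquad\text{for every admissible }\psi.
\end{equation}

We divide $I$ into consecutive intervals $J_j=[t_j,t_{j+1}]$, $0\le j<N$, such that
\begin{equation}\label{eq:split}
\mu(Q(\gamma,1,J_j))\le\Lambda/N.
\end{equation}
Let $\sigma_1\ge\sigma_2\ge\dots$ be the singular values of $\sigma$, with $\sigma_2=0$ if $d=1$. The proposition follows from the next two lemmas.

\begin{lemma}\label{lem:rankone}
If $\sigma_2\le\rho^{d+1}$, then \textup{(C)} holds.
\end{lemma}

\begin{proof}
Write $\sigma=a\otimes b+O(\rho^{d+1})$ with $|a|\le1$ and $|b|=1$. We show that the motion relative to $\gamma$ is governed by the coordinate along $b$. The core will be a thin slab or a thin tube.

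\emph{Step 1: The time-integrated field.} For $z\in B_{1/2}$ let
\[
v(t,z)=\mol u\rho(t,\gamma(t)+z)-\mol u\rho(t,\gamma(t)),
\]
and
\[
w_j(z)=\int_{J_j}v(t,z)\,dt,\qquad f_j(z)=\int_{J_j}\mol{|\nabla u|}\rho(t,\gamma(t)+z)\,dt.
\]
Then $|\nabla w_j|\le f_j$, and by \eqref{eq:split},
\begin{equation}\label{eq:beta}
\sup f_j+\int_{J_j}\|\nabla v(t,\cdot)\|_{L^\infty(B_{1/2})}\,dt\lesssim\beta:=\Lambda\rho^{-d}/N.
\end{equation}
Note that $\beta\le\rho$ and $N\beta^2\le\rho$. The function $\one_{J_j}(t)\varphi_\rho(x-\gamma(t)-z)$ is admissible by \eqref{eq:coarse}. So \eqref{eq:flat} gives
\[
|\nabla w_j-f_j\,a\otimes b|\lesssim\eta/N+\rho^{d+1}\beta\lesssim\Lambda\rho/N\qquad\text{on }B_{1/2}.
\]
Let $g_j(x)=\int_0^xf_j(sb)\,ds$ for $|x|\le1/2$. This function is nondecreasing and vanishes at $0$. Integrating $\nabla w_j$ from $0$ to $(b\cdot z)b$, and from there to $z$, we find
\begin{equation}\label{eq:oneD}
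|w_j(z)-a\,g_j(b\cdot z)|\lesssim\Lambda\rho/N\qquad\text{on }B_{1/2}.
\end{equation}

Let $h\le s\le1/8$ and let $H\subset[-s,s]$ be an interval. For $y\perp b$ with $|y|\le s$, \eqref{eq:oneD} shows that $|a|\osc_Hg_j\le C\Lambda\rho/N+\int_Hf_j(y+xb)\,dx$. Averaging in $y$ yields
\begin{equation}\label{eq:slab}
|a|\osc_Hg_j\lesssim\frac{\Lambda\rho}N+s^{1-d}\mu\bigl(\{(t,\gamma(t)+z):t\in J_j,\ |z|\le2s,\ \dist(b\cdot z,H)\le\rho\}\bigr).
\end{equation}
With $s=4\lambda h$, $H=[-s,s]$ and $S^*(\gamma,I)\le\Lambda$, we obtain in particular
\begin{equation}\label{eq:drift}
|a|\sum_j\max_{|x|\le4\lambda h}|g_j(x)|\lesssim\lambda\Lambda h=1/\lambda.
\end{equation}

\emph{Step 2: A discrete equation for most curves.} For $\gamma'\in\Gamma_0$ write $z(t)=\gamma'(t)-\gamma(t)$, $z_j=z(t_j)$ and $x_j=b\cdot z_j$. Let
\[
E_j(\gamma')=\int_{J_j}\one_{|z(t)|\le1/2}\,|u-\mol u\rho|(t,\gamma'(t))\,dt,
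\]
and call $\gamma'$ \emph{tame} if $\sum_jE_j(\gamma')\le h/\lambda$. By the compression bound, $\int\sum_jE_j\,dP\le\rho\mu(Q(e))\le\Lambda\rho$. Hence the set $Z_0$ of curves that are not tame satisfies
\[
P(Z_0)\le\lambda\Lambda\rho/h\le h^d.
\]
Put $\gamma^*=\gamma$ if (A1) holds, and otherwise let $\gamma^*$ be the curve in (A2). Both $\gamma$ and $\gamma^*$ are tame by Lemma~\ref{lem:riesz}. Quantities that belong to $\gamma^*$ are marked with a star.

Let $\gamma'$ be tame, and set $E_j'=E_j(\gamma')+E_j(\gamma)+2\delta$. On any subinterval of $J_j$ on which $|z|\le1/2$, the increment of $z$ differs from $\int v(t,z(t))\,dt$ by at most $E_j'$. By \eqref{eq:beta}, this increment is at most $C\beta+E_j'\le h/10$. Suppose now that
\begin{equation}\label{eq:inside}
|z(t)|\le3/8\qquad\text{for some }t\in J_j.
\end{equation}
Then $z$ stays in $B_{1/2}$ during $J_j$, and $\osc_{J_j}z\le C\beta+E_j'\le h/10$. We freeze the argument of $v$ at either endpoint and use \eqref{eq:beta} and \eqref{eq:oneD}. This gives
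\begin{equation}\label{eq:discrete}
|z_{j+1}-z_j-a\,g_j(x_i)|\le\epsilon_j\qquad\text{for both }i=j\text{ and }i=j+1,
\end{equation}
where $\epsilon_j=C(E_j'+\beta^2+\Lambda\rho/N)$. Since $N\delta\le h/\lambda$, we have $\sum_j\epsilon_j\lesssim h/\lambda$, and thus $\sum_j\epsilon_j\le h/10$.

\emph{Step 3: Monotonicity.} For $m\ge0$ define
\[
H_j(m)=\bigl[\min\{0,x_j^*\}-mh,\ \max\{0,x_j^*\}+mh\bigr],
\]
and, as long as $|z_j^*|\le3\lambda h$, let $q_j=|a|\osc_{H_j(3)}g_j$. Then $|a\,g_j(x_j^*)|\le q_j\le h$. Since $|z_0^*|\le h$, induction with \eqref{eq:discrete} shows that $|z_j^*|\le3\lambda h$ as long as $\sum_{i<j}q_i\le2\lambda h$. Let $k\le N$ be the first index with $\sum_{j<k}q_j\ge\lambda h$, and let $k=N$ if there is none. In either case,
\begin{equation}\label{eq:star}
|z_j^*|\le3\lambda h\qquad\text{for all }j\le k.
\end{equation}

For a tame curve put $p_j=\dist(x_j,H_j(0))$. If $j<k$ and \eqref{eq:inside} holds, we claim that
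\begin{equation}\label{eq:mono}
p_j\le p_{j+1}+\epsilon_j+\epsilon_j^*\quad\text{if }a\cdot b\ge0,\qquad p_{j+1}\le p_j+\epsilon_j+\epsilon_j^*\quad\text{if }a\cdot b<0.
\end{equation}
Indeed, let $a\cdot b\ge0$ and, say, $x_j>\max\{0,x_j^*\}$. Because $g_j$ is nondecreasing, \eqref{eq:discrete} with $i=j$ gives
\[
x_{j+1}\ge x_j-\epsilon_j,\qquad x_{j+1}-x_{j+1}^*\ge x_j-x_j^*-\epsilon_j-\epsilon_j^*.
\]
This is the first inequality. The second follows in the same way from \eqref{eq:discrete} with $i=j+1$. For $a\cdot b<0$, that argument also gives $|x_{j+1}^*|\le|x_j^*|+\epsilon_j^*$, so that $|x_k^*|\le2h$.

Let $j_0=0$ if $a\cdot b\ge0$, and $j_0=k$ otherwise. In both cases $|x^*_{j_0}|\le2h$. Suppose that a tame curve satisfies $|z_j|\le1/3$ and $p_j\le6h$ for some $j<k$. Then
\begin{equation}\label{eq:trap}
|z_i|\le3/8\quad\text{and}\quad p_i\le p_j+h/5\qquad\text{for all }i\text{ between }j\text{ and }j_0.
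\end{equation}
This follows by induction, moving from $j$ towards $j_0$. At each step \eqref{eq:inside} holds, so \eqref{eq:mono} gives the bound on $p_i$. Then $|x_i|\le4\lambda h$ by \eqref{eq:star}, and \eqref{eq:discrete} and \eqref{eq:drift} give $|z_i-z_j|\lesssim1/\lambda$.

\emph{Step 4: The core.} Suppose first that $\sum_{j<k}q_j\ge\lambda h$. We take
\begin{align*}
A&=\bigcup_{j<k}\{(t,\gamma(t)+z):t\in J_j,\ |z|\le1/4,\ b\cdot z\in H_j(4)\},\\
Z&=Z_0\cup\{\gamma'\in\Gamma_0:|z_{j_0}|\le1,\ |x_{j_0}|\le9h\}.
\end{align*}
By \eqref{eq:slab} with $s=1/8$ and $H=H_j(3)$, we have $\mu(A)\gtrsim\lambda h$. The compression bound gives $P(Z)\lesssim h\lesssim\mu(A)/\lambda$. If $\gamma'$ is tame, $r'\le h$, and $Q(e')$ meets $A$, then $|z_j|\le1/3$ and $p_j\le6h$ for some $j<k$. By \eqref{eq:trap}, $\gamma'\in Z$.

Suppose next that $k=N$ and $\sum_{j<N}q_j<\lambda h$. By \eqref{eq:star}, $\gamma^*$ cannot be a curve as in (A2). So (A1) holds and $\gamma^*=\gamma$. We take
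\[
A=Q(\gamma,h,I),\qquad Z=Z_0\cup\{\gamma'\in\Gamma_0:|z_{j_0}|\le2\lambda h\}.
\]
Then $\mu(A)\gtrsim\Lambda h^d$ and $P(Z)\lesssim(\lambda h)^d\lesssim\mu(A)/\lambda$. If $\gamma'$ is tame, $r'\le h$, and $Q(e')$ meets $A$, then $|z_j|\le5h/2$ for some $j<N$. By \eqref{eq:trap}, $|x_i|\le3h$ for $i$ between $j$ and $j_0$. Hence \eqref{eq:discrete} gives $|z_{j_0}-z_j|\le\sum_iq_i+h/10$, and again $\gamma'\in Z$.

In both cases $\mu(A)\ge N^{-2}$, and every $e'$ with $r'\le1$, $\gamma'\notin Z$ and $Q(e')\cap A\ne\emptyset$ belongs to $\mathcal B(I)$. So \eqref{eq:big} proves (C).
\end{proof}

\begin{lemma}\label{lem:ranktwo}
If $\sigma_2>\rho^{d+1}$, then \textup{(C)} holds with $Z=\emptyset$.
\end{lemma}

\begin{proof}
Here $d\ge2$. The core will consist of trajectories whose strain is small at all scales. Small active tubes cannot meet them, and ellipticity shows that they carry enough of $\mu$.

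By Lemma~\ref{lem:mass}, one of the intervals $J=J_j$ satisfies
\begin{equation}\label{eq:m0}
\mu(Q(\gamma,1/64,J))\ge m_0:=\rho^d/N,\qquad\mu(Q(\gamma,1,J))\le\Lambda/N\le\eta^{d+2}.
\end{equation}
We translate so that $\gamma(t_j)=0$.

\emph{Step 1: Mollified flows.} For $z\in\R^d$ and $\ell\ge0$, let $Y(\cdot,z,\ell)$ solve $\partial_tY=\mol u\ell(t,Y)$ on $J$, with $Y(t_j,z,\ell)=z$. By (H1), $Y$ is $C^1$ in $(z,\ell)$. Define
\[
f(z,\ell)=\int_J\mol{|\nabla u|}\ell(t,Y(t,z,\ell))\,dt,\qquad\Sigma(z,\ell)=S(Y(\cdot,z,\ell),10\ell,J),
\]
the latter for $\ell>0$. Then $f\lesssim\Sigma$. Both $|\nabla\mol u\ell|$ and $|\partial_\ell\mol u\ell|$ are bounded by $\mol{|\nabla u|}\ell$. Wherever $f\le1$, the linearized equations therefore give
\begin{equation}\label{eq:lin}
|\nabla_zY-\mathrm{Id}|+|\partial_\ell Y|\lesssim f,\qquad\Bigl|\nabla_zY(t_{j+1})-\mathrm{Id}-\int_J\mol{\nabla u}\ell(t,Y)\,dt\Bigr|\lesssim f^2.
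\end{equation}

Let $c_0=1/100$ and $z\in B_{3/4}$. By \eqref{eq:m0} and Lemma~\ref{lem:riesz} with $\tau=\eta/\Lambda$, the curve $\gamma$ solves the integral equation for $\mol u{c_0}$ on $J$ up to an error $O(\eta)$. The Lipschitz constant of this field on $B_{9/10}(\gamma(t))$ has time integral $\lesssim\Lambda/N$. Hence $Y(t,z,c_0)=\gamma(t)+z+O(\eta)$, and $\Sigma(z,c_0)<\eta$. Let
\[
\ell_0(z)=\sup\{\ell\in(0,c_0]:\Sigma(z,\ell)\ge\eta\},\qquad\sup\emptyset=0.
\]
For $\ell_0(z)\le\ell\le c_0$, continuity and \eqref{eq:lin} give
\begin{equation}\label{eq:above}
\Sigma(z,\ell)\le\eta\ \text{ if }\ell>0,\qquad f(z,\ell)+|\partial_\ell Y|\lesssim\eta,\qquad Y(t,z,\ell)=\gamma(t)+z+O(\eta).
\end{equation}

\emph{Step 2: A covering argument.} If $\ell_0(z)>0$, then the tube $T_z=Q(Y(\cdot,z,\ell_0(z)),10\ell_0(z),J)$ lies in $Q(\gamma,1,J)$ and has mass $\mu(T_z)=\eta(10\ell_0(z))^d$. By \eqref{eq:m0}, $\ell_0\le\eta$. The usual Vitali selection gives an at most countable disjoint family $T_{z_i}$, with $\ell_i=\ell_0(z_i)$ for $i\ge1$, such that every $T_z$ meets some $T_{z_i}$ with $\ell_0(z)\le2\ell_i$. By disjointness, $\sum_i\ell_i^d\le\eta^{d+1}$.

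For such a pair $z,z_i$ put $R=100\ell_i$. At a time when the two tubes meet, their centers are at most $30\ell_i$ apart. By \eqref{eq:above}, $Y(\cdot,z,R)$ and $Y(\cdot,z_i,R)$ are then at most $R$ apart. Since $\Sigma(z_i,R)\le\eta$, the Lipschitz constant of $\mol uR$ on $B_{9R}(Y(t,z_i,R))$ has time integral $O(\eta)$. Gronwall's lemma, applied backward in time, yields $|z-z_i|\le2R=200\ell_i$.

We now define
\[
\ell(z)=\sup_{y\in B_{3/4}}\bigl(\ell_0(y)-\eta|z-y|\bigr)^+.
\]
This function is $\eta$-Lipschitz, and $\ell_0\le\ell\le\eta$ on $B_{3/4}$. The set $\{\ell>0\}$ is covered by the balls with centers $z_i$ and radii $202\ell_i/\eta$. Therefore
\begin{equation}\label{eq:badset}
\Leb^d(\{\ell>0\})\lesssim\eta.
\end{equation}
On $B_{3/4}$ we set
\[
\Phi_t(z)=Y(t,z,\ell(z)),\qquad f(z)=f(z,\ell(z)),\qquad w(z)=\Phi_{t_{j+1}}(z)-z.
\]
By \eqref{eq:lin} and \eqref{eq:above}, the map $z\mapsto\Phi_t(z)-\gamma(t)-z$ has size $O(\eta)$ and Lipschitz constant $O(\eta)$. Since $|\nabla\ell|\le\eta$, the chain rule gives
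\begin{equation}\label{eq:gradw}
\nabla w(z)=\int_J\mol{\nabla u}{\ell(z)}(t,\Phi_t(z))\,dt+O(\eta f(z))\qquad\text{for almost every }z\in B_{3/4}.
\end{equation}

\emph{Step 3: Tubes near the new trajectories.} Let $e'\in\Omega$ satisfy $r'\le h$ and $I'\subset J$, and let $z\in B_{1/2}$. We claim that
\begin{equation}\label{eq:small}
Q(e')\cap Q(\Phi_\cdot(z),\ell(z),J)\ne\emptyset\qquad\Longrightarrow\qquad r'\le\ell(z).
\end{equation}
Suppose instead that the tubes meet at a time $t$ and that $r'>\ell(z)$. Let $R=4r'$ and $y=Y(\cdot,z,R)$. By \eqref{eq:above}, $|\gamma'(t)-y(t)|\le3r'$. Let $I''\subset I'$ be the largest interval containing $t$ on which $|\gamma'-y|\le R$. As $\Sigma(z,R)\le\eta$, we have $S(\gamma',R,I'')\lesssim\eta$. Lemma~\ref{lem:riesz} with $\tau=\eta^{1/d}\le\rho^2$ gives
\[
\osc_{I''}(\gamma'-y)\le\delta+\int_{I''}|u-\mol uR|(\gamma')+\int_{I''}|\mol uR(\gamma')-\mol uR(y)|\lesssim\delta+\Lambda\rho^2R+\eta R.
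\]
This is smaller than $r'/2$, so $I''=I'$. But then $\mu(Q(e'))\lesssim\eta(r')^d$, which contradicts Lemma~\ref{lem:mass}.

\emph{Step 4: Admissible test functions.} Let $\chi$ be a Borel function that vanishes outside $B_{1/2}$, with $|\chi|\le1$. Put $\psi_\chi=0$ for $t\notin J$, and for $t\in J$ let
\begin{equation}\label{eq:psichi}
\psi_\chi(t,x)=\int_{\{\ell>0\}}\chi(z)\varphi_{\ell(z)}(x-\Phi_t(z))\,dz+\frac{\chi\one_{\{\ell=0\}}}{\det\nabla_zY(t,\cdot,0)}\bigl(Y(t,\cdot,0)^{-1}(x)\bigr).
\end{equation}
Then, for every continuous function $g$ and every $t\in J$,
\begin{equation}\label{eq:dual}
\int\psi_\chi(t,x)g(x)\,dx=\int\chi(z)\mol g{\ell(z)}(\Phi_t(z))\,dz.
\end{equation}

The function $\psi_\chi$ vanishes outside $Q(\gamma,2/3,J)$. By the contraction principle, every $x\in B_{2/3}(\gamma(t))$ equals $\Phi_t(\bar z)$ for a unique $\bar z\in B_{3/4}$. A point $z$ contributes to the integral in \eqref{eq:psichi} only if $|z-\bar z|\le2\ell(z)$, and then $\ell(z)$ and $\ell(\bar z)$ are comparable. Hence $|\psi_\chi|\lesssim1$.

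For $\chi=\one_{B_{1/32}}$ we also have $\psi_\chi\gtrsim1$ on $Q(\gamma,1/64,J)$. If $\ell(\bar z)>0$, this comes from the points with $|z-\bar z|\le\ell(\bar z)/8$ in the first term. If $\ell(\bar z)=0$, it comes from the second term. Taking $g=|\nabla u(t,\cdot)|$ in \eqref{eq:dual} and using \eqref{eq:m0}, we conclude that
\begin{equation}\label{eq:fmass}
\int_{B_{1/32}}f\,dz\gtrsim m_0,\qquad\int_{B_{1/2}}f\,dz\lesssim\Lambda/N.
\end{equation}

Next we check that every $\psi_\chi$ is admissible. By \eqref{eq:big}, the tubes in $\mathcal B(J)$ contribute $\lesssim1/\eta$ to $[\psi_\chi]$. Any other tube that contributes has $r'\le h$ and $I'\subset J$. By \eqref{eq:small}, the second term of \eqref{eq:psichi} vanishes on it. For $z\in B_{1/2}$ with $\ell(z)>0$, let $\omega_z$ be the weight of Lemma~\ref{lem:inter} for $\xi=\Phi_\cdot(z)$, $V=\mol u{\ell(z)}(\cdot,\xi)$ and the radius $\ell(z)$. Hypothesis \eqref{eq:interhyp} follows from $\Sigma(z,\ell(z))\le\eta$ and Poincar\'e's inequality. By \eqref{eq:small} and \eqref{eq:bump},
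\[
\osc_{Q(e')}\psi_\chi\lesssim\int_{B_{1/2}\cap\{\ell>0\}}\ell(z)^{-d}\omega_z(e')\,dz.
\]
By Lemma~\ref{lem:inter}, the right-hand side has $\nu$-integral $\lesssim\Lambda\rho^{-d}\le1/\eta$. So $\psi_\chi$ is admissible.

We apply \eqref{eq:flat} to $\psi_\chi$, where $\chi(z)$ is the sign of one entry of the matrix
\[
\int_J\mol{\nabla u-\sigma|\nabla u|}{\ell(z)}(t,\Phi_t(z))\,dt,\qquad z\in B_{1/2}.
\]
Summing over the entries and using \eqref{eq:dual}, \eqref{eq:gradw} and \eqref{eq:fmass}, we arrive at
\begin{equation}\label{eq:E}
\nabla w=\sigma f+E,\qquad\|E\|_{L^1(B_{1/2})}\lesssim\eta\Lambda/N.
\end{equation}

\emph{Step 5: Ellipticity.} Choose orthonormal bases in the domain and the target of $w$ in which $\sigma$ is the diagonal matrix of its singular values. Given an index $k$, choose $i\in\{1,2\}\setminus\{k\}$. The identity $\partial_k\partial_iw_i=\partial_i\partial_kw_i$ then reads
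\[
\sigma_i\,\partial_kf=\partial_iE_{ik}-\partial_kE_{ii}
\]
in the sense of distributions. Hence $\Delta f=\sum_{i,k}\partial_i\partial_kF_{ik}$ in the interior of $B_{1/2}$, for a bounded matrix field $F$ that vanishes outside $B_{1/2}$ and satisfies
\[
\|F\|_{L^1}\lesssim\rho^{-d-1}\eta\Lambda/N=\Lambda\rho\,m_0\le m_0/\lambda.
\]
Let $\mathcal TF=\sum_{i,k}\partial_i\partial_k\Delta^{-1}F_{ik}$, a sum of second-order Riesz transforms. The function $f-\mathcal TF$ is harmonic in the interior of $B_{1/2}$. By the mean value property,
\[
f=\mathcal TF+\varphi_{1/8}*f-\varphi_{1/8}*\mathcal TF\qquad\text{almost everywhere in }B_{1/32}.
\]
The second term is $\gtrsim m_0$ by \eqref{eq:fmass}. The third is $O(m_0/\lambda)$, since the Riesz transforms of $\varphi_{1/8}$ are bounded. For the first, the weak $L^1$ estimate \cite[Chapter II]{Ste} gives $\Leb^d(\{|\mathcal TF|>m_0/\sqrt\lambda\})\lesssim1/\sqrt\lambda$. So $f\gtrsim m_0$ on $B_{1/32}$ outside a set of measure $O(1/\sqrt\lambda)$.

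Let $U=B_{1/32}\cap\{\ell=0\}$ and $A=\{(t,\Phi_t(z)):t\in J,\ z\in U\}$. On $U$, the map $\Phi_t$ is the flow of $u$, and its Jacobian is $1+O(\eta)$. In view of \eqref{eq:badset},
\[
\mu(A)\gtrsim\int_Uf\,dz\gtrsim m_0,
\]
so that $\mu(A)\ge N^{-2}$. By \eqref{eq:small}, every $e'$ with $r'\le1$ and $Q(e')\cap A\neq\emptyset$ belongs to $\mathcal B(J)$. Thus \eqref{eq:big} proves (C) with $Z=\emptyset$.
\end{proof}

This completes the proofs of Proposition~\ref{prop:alt} and Theorem~\ref{thm:1}.

\section{Stability at the endpoint: Proof of Theorem~\ref{thm:2}}\label{s:pde}

We first put Theorem~\ref{thm:1} into integrated form. For a field $u$ as in \eqref{eq:BV}, let $\err(\gamma)\in[0,\infty]$ be the least $\delta'$ for which $\gamma$ is a $\delta'$-trajectory of $u$. Recall that $c(z)=\log^\alpha(1+z/\delta)$ and $\alpha<1/n$.

\begin{lemma}\label{lem:coupling}
Let $\Pi$ be a measure on $\Gamma\times\Gamma$ of finite mass $|\Pi|$ whose marginals have compression at most $M$. Then, with a constant depending only on $d$ and $\alpha$,
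\[
\int c(\|\gamma-\gamma'\|_\infty)\,d\Pi\lesssim\int c(|\gamma(0)-\gamma'(0)|)\,d\Pi+|\Pi|+MK+\frac1\delta\int\bigl(\err(\gamma)+\err(\gamma')\bigr)\,d\Pi.
\]
\end{lemma}

\begin{proof}
Define
\[
F_0=\log\Bigl(1+\frac{|\gamma(0)-\gamma'(0)|+\err(\gamma)+\err(\gamma')}\delta\Bigr),\qquad F_1=\log\Bigl(1+\frac{\|\gamma-\gamma'\|_\infty}\delta\Bigr).
\]
For $\lambda\ge1$, apply Theorem~\ref{thm:1} with tolerance $\delta\exp(\lambda^n)$ to the sum of the marginals of $\Pi|_{\{F_0\le\lambda^n\}}$. This gives
\[
\Pi(\{F_1>C\lambda^n\})\le\Pi(\{F_0>\lambda^n\})+CMK/\lambda.
\]
Multiply by $\lambda^{n\alpha-1}$ and integrate over $\lambda\ge1$. As $n\alpha<1$, we obtain
\[
\int F_1^\alpha\,d\Pi\lesssim|\Pi|+\int F_0^\alpha\,d\Pi+MK.
\]
Finally, $F_0^\alpha\le c(|\gamma(0)-\gamma'(0)|)+1+(\err(\gamma)+\err(\gamma'))/\delta$, because $c$ is subadditive and $c(z)\le1+z/\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
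Constants may now depend on the quantities listed in the theorem. We denote by $W$ a standard Brownian motion, so that $\mathbb E\max_{[0,T]}|W|\lesssim\sqrt T$.

\emph{Case \textup{(a)}.} Under these hypotheses, \eqref{eq:ad} has at most one solution in $L^\infty(L^1\cap L^\infty)$; see \cite{Amb} for $\kappa=0$ and \cite[Section 4]{Fig} for $\kappa>0$. Mollifying $u_1$ and $u_2$ in space does not increase $K_1$, $\|u_1-u_2\|_{L^1(L^1)}$ or $\|(\nabla\cdot u_i)^-\|_{L^1(L^\infty)}$. The solutions for the mollified fields are uniformly bounded in $L^1\cap L^\infty$, tight, and weakly equicontinuous in time. By uniqueness they converge to $\theta_i(t)$ weakly in $L^1$ for every $t$. Since \eqref{eq:D} is lower semicontinuous under this convergence, we may assume that both fields are smooth in space.

Let $X^i$ solve $X_t^i(x)=x+\int_0^tu_i(s,X_s^i(x))\,ds+\sqrt{2\kappa_i}\,W_t$, with the same $W$ for $i=1,2$. Then $\theta_i(t)=\mathbb E[(X_t^i)_\#\theta_i^0]$. For every path $W$, the Jacobian of $X_t^i$ is at least $\exp(-\|(\nabla\cdot u_i)^-\|_{L^1(L^\infty)})$.

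Fix $W$, and set
\[
u(t,x)=u_1(t,x+\sqrt{2\kappa_1}\,W_t),\qquad\gamma_x^i(t)=X_t^i(x)-\sqrt{2\kappa_1}\,W_t.
\]
The field $u$ satisfies \eqref{eq:BV} with $K=K_1$. With respect to $u$, we have $\err(\gamma_x^1)=0$ and
\[
\err(\gamma_x^2)\le\int_0^T|u_1-u_2|(t,X_t^2(x))\,dt+2\sqrt2\,\varkappa\max_{[0,T]}|W|.
\]
Let $\pi$ be an optimal plan between $(\theta_1^0-\theta_2^0)^+$ and $(\theta_1^0-\theta_2^0)^-$. Let $\Pi_W$ be the sum of the image of $\pi$ under $(x,y)\mapsto(\gamma_x^1,\gamma_y^1)$ and the image of $|\theta_2^0|\,dx$ under $x\mapsto(\gamma_x^1,\gamma_x^2)$. The mass of $\Pi_W$ and the compression of its marginals are bounded independently of $W$. We test the identity
\[
\theta_1(t)-\theta_2(t)=\mathbb E\bigl[(X_t^1)_\#(\theta_1^0-\theta_2^0)\bigr]+\mathbb E\bigl[(X_t^1)_\#\theta_2^0-(X_t^2)_\#\theta_2^0\bigr]
\]
with the functions $\zeta$ in \eqref{eq:D} and find
\[
\D_{\delta,\alpha}(\theta_1(t),\theta_2(t))\le\mathbb E\int c(\|\gamma-\gamma'\|_\infty)\,d\Pi_W.
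\]
Applying Lemma~\ref{lem:coupling} for each $W$ and taking the expectation proves \eqref{eq:stab}.

\emph{Case \textup{(b)}.} Since $\theta_i\ge0$ and $u_i\theta_i\in L^1(L^1)$, the superposition principle \cite[Theorem 2.5]{Tre} applies. It provides a finite measure $P_i$ on $\Gamma$ with time marginals $\theta_i(t)\,dx$ such that, under the normalized measure, $\gamma(t)-\gamma(0)-\int_0^tu_i(s,\gamma(s))\,ds$ has the law of $\sqrt{2\kappa_i}\,W$. Thus $P_i$ has compression at most $\|\theta_i\|_{L^\infty}$, and with respect to $u_1$,
\[
\int\err(\gamma)\,dP_i\lesssim\|u_1-u_i\|_{L^1(L^1)}+\sqrt{\kappa_iT}.
\]
Disintegrate $P_1$ and $P_2$ with respect to the starting point, and glue them along an optimal plan between $\theta_1^0$ and $\theta_2^0$. The resulting measure $\Pi$ couples $\theta_1(t)$ and $\theta_2(t)$ at every time. Lemma~\ref{lem:coupling} with $u=u_1$ gives \eqref{eq:stab}.
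\end{proof}

\end{document}
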